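\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amssymb, amsfonts}

\def\AA{{\mathbb A}}
\def\CC{{\mathbb C}}
\def\KK{{\mathbb K}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\x{{\mathbf x}}
\def\y{{\mathbf y}}
\def\Bcal{{\mathcal B}}
\def\Ecal{{\mathcal E}}
\def\Lcal{{\mathcal L}}
\def\Mcal{{\mathcal M}}
\def\Ocal{{\mathcal O}}
\def\Pcal{{\mathcal P}}
\def\Rcal{{\mathcal R}}
\def\Vcal{{\mathcal V}}
\def\Zcal{{\mathcal Z}}
\def\hhat{{\widehat h}}
\def\Kbar{{\bar K}}
\def\ess{\mathrm{ess}}
\def\ord{\mathrm{ord}}
\def\mult{\mathrm{mult}}
\def\Div{\mathrm{div}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title[Horseshoe reduction and the optimal Bogomolov bound]{Horseshoe reduction implies the optimal Bogomolov bound for endomorphisms of $\PP^N$}
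\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{37P30, 11G50, 14G40}

\begin{abstract}
Let $K$ be a number field, or the function field of a curve in any characteristic. Let $\varphi:\PP^N_K\to\PP^N_K$ be a morphism which degenerates totally, in an explicit general way, at one place of $K$. We prove that every positive-dimensional proper subvariety $Z$ which lies in no proper preperiodic subvariety has canonical height at least $c/\omega(Z)$, where $\omega(Z)$ is the least degree of a hypersurface containing $Z$. This is the dynamical analogue of the Amoroso--David conjecture, in every codimension and with no logarithmic loss. For polynomial maps no positive-dimensional proper subvariety of $\AA^N$ is excluded, and the constant is uniform. In particular, for almost all polynomial endomorphisms of $\AA^N_\QQ$ of degree $d>N$ the bound is $c(N,d)\,h(\varphi)/\omega(Z)$, which is optimal in both $\varphi$ and $Z$. We give two applications. The first solves Lehmer's problem for the dynamical Mahler measures of these polynomial maps. The second concerns small points on hypersurfaces and components of iterated preimages.
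\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field, or the function field $k(C)$ of a complete nonsingular curve over an algebraically closed field $k$ of any characteristic. Fix $N\geq2$ and $d\geq2$, and let $\varphi:\PP^N_K\to\PP^N_K$ be a morphism given by forms of degree $d$. By a {\em subvariety} we mean an integral closed subscheme $Z$ of $\PP^N_{\Kbar}$. Its {\em essential minimum} $\ess_\varphi(Z)$ is the infimum of the numbers $\theta$ for which the points of canonical height at most $\theta$ are Zariski-dense in $Z$. Up to a factor of at most $N+1$, this is the normalized canonical height $\hhat_\varphi(Z)$. The {\em obstruction index} $\omega(Z)$ of a proper subvariety is the least degree of a hypersurface over $\Kbar$ containing it.

Over function fields, lower bounds for canonical heights come from bad reduction. Benedetto \cite{Benedetto} and Baker \cite{Baker} used a place of bad reduction to show that a non-isotrivial endomorphism of $\PP^1_K$ has only finitely many small $K$-rational points. Petsche--Szpiro--Tepper \cite{PST} proved that every non-isotrivial endomorphism of $\PP^N_K$ has a place without potential good reduction. We ask here what such a place says about small points over $\Kbar$.

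The expected answer is the dynamical Bogomolov conjecture, which predicts that $\ess_\varphi(Z)>0$ unless $Z$ is special. See Zhang \cite{Zhang} and Ghioca--Tucker--Zhang \cite{GTZ} for number fields, and Gauthier--Vigny \cite{GauthierVigny} for function fields. Apart from maps which come from algebraic groups, most of what is known concerns split maps of $(\PP^1)^N$; see Ghioca--Nguyen--Ye \cite{GNY} and the uniform results of Ji--Yap \cite{JiYap}. For the companion Manin--Mumford problem, Dujardin--Favre--Ruggiero \cite{DFR} treat regular polynomial maps of the plane under a condition at infinity, and Fakhruddin \cite{Fakhruddin} treats very general complex endomorphisms of $\PP^N$. Gauthier--Taflin \cite{GauthierTaflin} have recently proved sparsity and uniformity theorems for general maps and subvarieties of bounded degree.

The quantitative problem asks how small $\ess_\varphi(Z)$ can be as $Z$ varies. For the power map, Amoroso--David \cite{AmorosoDavid} conjectured that the essential minimum is at least $c(N)/\omega(Z)$ whenever $Z$ is a subvariety of the torus lying in no proper coset. They proved this up to a power of $\log\omega(Z)$; see also Amoroso--Viada \cite{AmorosoViada}, and Galateau \cite{Galateau} for abelian varieties. The logarithm plays the same role here as it does in Dobrowolski's theorem on Lehmer's problem. Our main result is the dynamical form of this conjecture, without the logarithm, for maps with one bad place of the following kind.

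Fix coordinates $\x=(x_0,\dots,x_N)$. Let $v$ be a non-archimedean place of $K$, with valuation ring $\Ocal_v\subset K$. We call $v$ a {\em horseshoe place} for $\varphi$ if
\begin{equation}\label{HorseshoeModel}
\varphi=(\pi F_0:F_1:\dots:F_N),\qquad F_i\in\Ocal_v[\x],\quad \pi\in K,\quad 0<|\pi|_v<1,
\end{equation}
where the reductions $\tilde F_i$ satisfy the following conditions over an algebraic closure of the residue field:
\begin{quote}
{\bf (H1)} The common zeros of $\tilde F_1,\dots,\tilde F_N$ form a set $\Sigma$ of $d^N$ distinct points, at none of which $x_0\tilde F_0$ vanishes. \\
{\bf (H2)} Any $N-1$ independent linear combinations of $\tilde F_1,\dots,\tilde F_N$ cut out an irreducible curve.
\end{quote}
We put $\lambda_v=-\log|\pi|_v$. When $d>N$, both conditions hold for general forms $\tilde F_i$ (see \S\,\ref{ExistenceSect}). The maps for which $v$ is a horseshoe place form a $v$-adically open set.

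\begin{thm}\label{MainTheorem}
Suppose that $\varphi:\PP^N_K\to\PP^N_K$ has a horseshoe place. Then there are a constant $c(\varphi)>0$ and finitely many proper periodic subvarieties $Y_i$ with the following property. If $Z$ is a subvariety with $0<\dim Z<N$, and no iterate $\varphi^n(Z)$ is contained in any $Y_i$, then
\begin{equation*}
\ess_\varphi(Z)\geq\hhat_\varphi(Z)\geq\frac{c(\varphi)}{\omega(Z)}.
\end{equation*}
\end{thm}

In particular the bound holds whenever $Z$ lies in no proper preperiodic subvariety. Chardin's inequality \cite{Chardin} states that
\begin{equation}\label{ChardinIneq}
\omega(Z)\leq N(\deg Z)^{1/\operatorname{codim}Z},
\end{equation}
so we also get a lower bound of order $(\deg Z)^{-1/\operatorname{codim}Z}$. Nothing depends on the field of definition of $Z$.

We say that $\varphi$ is {\em polynomial} if its zeroth coordinate is a multiple of $x_0^d$. For such maps there are no exceptions in $\AA^N=\{x_0\neq0\}$, and all the horseshoe places contribute. Put
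\begin{equation*}
\Lambda(\varphi)=\sum_{v\text{ horseshoe}}n_v\lambda_v,
\end{equation*}
where the $n_v$ are the weights in the product formula.

\begin{thm}\label{PolyTheorem}
There is a constant $c(N,d)>0$ such that, for every polynomial endomorphism $\varphi$ and every subvariety $Z$ which meets $\AA^N$ and has $0<\dim Z<N$,
\begin{equation*}
\ess_\varphi(Z)\geq\hhat_\varphi(Z)\geq c(N,d)\,\frac{\Lambda(\varphi)}{\omega(Z)}.
\end{equation*}
\end{thm}

Let $h(\varphi)$ be the Weil height of the vector of coefficients of $\varphi$. When $d>N$ we have $\Lambda(\varphi)\geq\frac12h(\varphi)$ for almost all polynomial endomorphisms over $\QQ$, and $\Lambda(\varphi)=h(\varphi)$ for general ones over $k(t)$; see Proposition~\ref{ExistenceProp}. For these maps Theorem~\ref{PolyTheorem} is optimal up to the value of $c(N,d)$. Indeed, let $Z$ be a component of $\varphi^{-n}(Z_0)$, where $Z_0$ is a coordinate subspace meeting $\AA^N$. Then $\omega(Z)\leq d^n$ and $\hhat_\varphi(Z)=d^{-n}\hhat_\varphi(Z_0)\ll d^{-n}(h(\varphi)+1)$. An explicit map with $\Lambda(\varphi)=h(\varphi)$ is
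\begin{equation}\label{Example}
\varphi(x,y)=\bigl(t(x^d-y-1),\ t(y^d-x)\bigr)\qquad\text{over }\CC(t),\quad d\geq3.
\end{equation}

Both theorems rest on one local inequality, which we prove in \S\,\ref{LocalSect}. At a horseshoe place, the $n$-th preimage of the unit polydisc consists of $d^{Nn}$ small polydiscs. We attach to $Z$ and each polydisc a cycle over the residue field. If the canonical measure of $Z$ loses little mass from one level to the next, these cycles are numerically close to unions of the curves in {\bf (H2)}. Each of those curves passes exactly once through every point of $\Sigma$, so the mass is divided almost equally among the polydiscs of the next level. The errors are summable, and $Z$ must therefore meet a positive proportion of the polydiscs. A hypersurface of degree $\omega$ meets a proportion at most $\omega d^{-n}$ of them. Mass must therefore be lost by the time $d^n$ is comparable to $\omega(Z)$, and lost mass is paid for in height.

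The idea of proving a Bogomolov statement at a single totally degenerate place is due to Gubler \cite{Gubler}, for abelian varieties. The nonnegativity of the local heights of a polynomial map, which we use for Theorem~\ref{PolyTheorem}, is also a key point in \cite{GauthierTaflin}. For Theorem~\ref{MainTheorem} we replace it by a quantitative special case of Yuan's equidistribution theorem \cite{Yuan}, in the spirit of Yap \cite{Yap}, which we prove directly. The two applications are given in \S\,\ref{ApplicationsSect}.

We do not prove the dynamical Bogomolov conjecture for all maps, and we do not settle whether {\bf (H2)} can hold when $3\leq d\leq N$. Some condition of this kind is needed. The map $\pi^{-1}(x^d-x,\,y^d-y)$ satisfies {\bf (H1)} in residue characteristic zero, and it has a Zariski-dense set of periodic lines.

\section{Preliminaries}

\subsection{Review of canonical heights}\label{HeightSect}

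Let $M_K$ be the set of places of $K$. If $K$ is a number field, $|\cdot|_v$ extends a standard absolute value of $\QQ$ and $n_v=[K_v:\QQ_v]/[K:\QQ]$. If $K=k(C)$, then $|\cdot|_v=\exp(-\ord_v(\cdot))$ and $n_v=1$. We write $\|\x\|_v=\max_i|x_i|_v$.

Let $\Phi$ be a model for $\varphi$, that is, an $(N+1)$-tuple of forms over $K$ which defines it. As in \cite{PST}, consider the homogeneous local height
\begin{equation*}
G_v(\x)=\lim_{n\to\infty}d^{-n}\log\|\Phi^n(\x)\|_v .
\end{equation*}
We have $G_v\circ\Phi=dG_v$ and $\bigl|G_v(\x)-\log\|\x\|_v\bigr|\leq c_v$, with $c_v=0$ for almost all $v$. Replacing $\Phi$ by $a\Phi$ adds $\frac1{d-1}\log|a|_v$ to $G_v$. For a form $s$ of degree $e$ put
\begin{equation*}
\|s\|_v(\x)=|s(\x)|_v\exp(-eG_v(\x)).
\end{equation*}
This is a continuous function on the Berkovich projective space over $K_v$. These norms define the canonical semipositive adelic metric on $L=\Ocal(1)$, which we denote by $\bar L$.

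Let $Z$ be a subvariety of dimension $r$. Its normalized height is
\begin{equation*}
\hhat_\varphi(Z)=\frac{\bar L^{r+1}\cdot Z}{(r+1)\deg Z},
\end{equation*}
which does not depend on $\Phi$. If $Z$ is defined over $K$, let $\mu_{Z,v}$ be the probability measure $(\deg Z)^{-1}c_1(\bar L)_v^r\wedge\delta_Z$ of \cite{ChambertLoir}. If $Z$ is defined over a finite extension $K'$, let $\mu_{Z,v}$ be the average of the images of the measures $\mu_{Z,v'}$, for $v'\mid v$, with weights $[K'_{v'}:K_v]/[K':K]$.

\begin{prop}\label{HeightProp}
Let $Z$ be a subvariety of dimension $r$.
\begin{quote}
{\bf (a)} $0\leq\hhat_\varphi(Z)\leq\ess_\varphi(Z)\leq(r+1)\hhat_\varphi(Z)$. \\
{\bf (b)} $\hhat_\varphi(\varphi(Z))=d\,\hhat_\varphi(Z)$ and $\varphi_*\mu_{Z,v}=\mu_{\varphi(Z),v}$. \\
{\bf (c)} Let $r\geq1$, let $s\in K[\x]$ be a form of degree $e$ which does not vanish on $Z$, and write $Z\cdot\Div(s)=\sum_im_iZ_i$. Then
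\begin{equation*}
(r+1)e\,\hhat_\varphi(Z)=r\sum_i\frac{m_i\deg Z_i}{\deg Z}\,\hhat_\varphi(Z_i)-\sum_vn_v\int\log\|s\|_v\,d\mu_{Z,v}.
\end{equation*}
\end{quote}
\end{prop}

\begin{proof}
For {\bf (a)} and {\bf (b)} see Zhang \cite{Zhang} and Chambert-Loir \cite{ChambertLoir}, and over function fields Gubler \cite{Gubler}, \cite{GublerEqui}. Part {\bf (c)} is the induction formula of Chambert-Loir--Thuillier \cite{CLT}; see also \cite{GublerHertel}.
\end{proof}

Since the heights $\hhat_\varphi(Z_i)$ are nonnegative, part {\bf (c)} gives
\begin{equation}\label{HeightIneq}
(r+1)e\,\hhat_\varphi(Z)\geq-\sum_vn_v\int\log\|s\|_v\,d\mu_{Z,v}.
\end{equation}

\subsection{Review of non-archimedean measures}\label{MeasureSect}

Let $Z$ be a projective variety of dimension $r$ over a complete discretely valued field, and let $L$ be an ample line bundle on $Z$. The measure $c_1(\bar L)^r$ of a continuous semipositive metric on $L$ has total mass $L^r$. We need two further facts.
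\begin{quote}
{\bf (M1)} Suppose that the metric comes from a nef line bundle $\Lcal$ extending $L^{\otimes m}$ on a flat projective model $\Zcal$. Then the measure is carried by the points which reduce to generic points of the special fiber. A component $W$ of multiplicity $m_W$ receives the mass $m^{-r}m_W(\Lcal^r\cdot W)$. \\
{\bf (M2)} If two continuous semipositive metrics agree on an open subset of the Berkovich space of $Z$, then so do their measures.
\end{quote}
The first is the definition in \cite{ChambertLoir}, applied to the normalization of $\Zcal$. The second follows from the local construction of these measures by Chambert-Loir--Ducros \cite{CLD}. The measures are also compatible with extension of the valued field.

\subsection{Dynamics at a horseshoe place}\label{DynSect}

Let $v$ be a horseshoe place, and use the model $\Phi=(\pi F_0,F_1,\dots,F_N)$. We drop the subscript $v$. Let $U=\{|x_0|=\|\x\|\}$ be the closed unit polydisc, which is compact in the Berkovich space, and put $U_n=\varphi^{-n}(U)$.

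\begin{lem}\label{GreenLemma}
We have $U=U_0\supset U_1\supset U_2\supset\cdots$, and:
\begin{quote}
{\bf (a)} $\log\|\x\|-\lambda\leq G(\x)\leq\log\|\x\|$ everywhere; \\
{\bf (b)} $G(\x)=\log\|\x\|$ outside $U$; \\
{\bf (c)} $G(\x)\leq\log\|\x\|-\lambda/d$ on $U_1$.
\end{quote}
\end{lem}

\begin{proof}
Put $\theta(\x)=\log\|\Phi(\x)\|-d\log\|\x\|$, so that
\begin{equation*}
G(\x)=\log\|\x\|+\sum_{j\geq0}d^{-j-1}\theta(\Phi^j(\x)).
\end{equation*}
Normalize $\|\x\|=1$. By {\bf (H1)} the forms $\tilde F_0,\dots,\tilde F_N$ have no common zero, so $-\lambda\leq\theta\leq0$. This gives {\bf (a)}. If $\x\notin U$, then its reduction lies on $x_0=0$, and hence not in $\Sigma$. Thus $\max_{i\geq1}|F_i(\x)|=1$, so that $\theta(\x)=0$ and $\varphi(\x)\notin U$. This gives the inclusions and {\bf (b)}. If $\varphi(\x)\in U$, then $\|\Phi(\x)\|=|\pi F_0(\x)|$. So $\theta(\x)=-\lambda$, which gives {\bf (c)}.
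\end{proof}

\subsection{Existence of horseshoe places}\label{ExistenceSect}

The results of this subsection show that the hypothesis is often satisfied. They are not used in the proofs of the two theorems. We write a polynomial map as $F/b$, where $b$ is a scalar and $F=(F_1,\dots,F_N)$, and we take $F_0=x_0^d$.

\begin{prop}\label{ExistenceProp}
Assume that $d>N$.
\begin{quote}
{\bf (a)} Over any algebraically closed field, and for any $\tilde F_0\neq0$, a general tuple $(\tilde F_1,\dots,\tilde F_N)$ satisfies {\bf (H1)} and {\bf (H2)}. \\
{\bf (b)} Among the polynomial endomorphisms over $\QQ$ with $h(\varphi)\leq\log X$, the proportion with $\Lambda(\varphi)\geq\frac12h(\varphi)$ tends to $1$ as $X\to\infty$. \\
{\bf (c)} If $b$ and the coefficients of $F$ are general polynomials of degree $m\geq1$ in $k[t]$, then $\varphi=F/b$ has $\Lambda(\varphi)=h(\varphi)=m$.
\end{quote}
\end{prop}

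\begin{proof}
{\bf (a)} Condition {\bf (H1)} follows from Bertini's theorem. For {\bf (H2)} we use a theorem of Benoist \cite{Benoist}. If $V\subset\PP^N$ is integral of dimension $n\geq2$, then the hypersurfaces of degree $d$ which fail to cut out an irreducible and generically reduced divisor on $V$ form a set of codimension at least $\binom{d+n-1}{d}-n$. This number is at least $d-1$.

Let $\Pcal$ be the space of forms of degree $d$. Let $\Rcal_i\subset\Pcal^i$ be the constructible set of tuples whose zero scheme is not integral of codimension $i$. A generically reduced complete intersection is reduced. So Benoist's theorem and induction on $i$ show that $\Rcal_i$ has codimension at least $d-1\geq N$ for $i\leq N-1$. Thus each choice of $N-1$ independent linear combinations excludes a subset of $\Pcal^N$ of codimension at least $N$. This subset depends only on the span of the combinations, which varies in a projective space of dimension $N-1$. The union of the excluded subsets is therefore not dense.

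{\bf (b)} The conditions are constructible over $\ZZ$. By {\bf (a)} there is a nonzero integer polynomial $\Delta$ in the coefficients of $F$ such that they hold modulo every prime $p\nmid\Delta(F)$. Hence
\begin{equation*}
\Lambda(F/b)\geq\log b-\sum_{p\mid\Delta(F)}\ord_p(b)\log p.
\end{equation*}
Choose $b$ uniformly among the integers in $[1,X]$, and the coefficients of $F$ uniformly among the integers in $[-X,X]$. For $p\leq X$, the probability that $p\mid\Delta(F)$ is $O(1/p)$, and the mean of $\ord_p(b)$ is at most $1/(p-1)$. So the last sum has bounded mean, as does $\log(X/b)$. It follows that $\Lambda(F/b)\geq\frac12\log X$ with probability tending to $1$. The primitive tuples $(b,F)$ form a positive proportion of all tuples, so the same is true among them.

{\bf (c)} By {\bf (a)}, each of the $m$ simple zeros of $b$ is a horseshoe place with $\lambda_v=1$.
\end{proof}

Part {\bf (a)} also shows that, for $d>N$, a positive proportion of all endomorphisms of $\PP^N_\QQ$ have a horseshoe place. It suffices to impose a congruence condition modulo $p^2$ for one large prime $p$.

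{\em Example.} We check that $t=\infty$ is a horseshoe place for the map (\ref{Example}). Condition {\bf (H1)} holds because $y^{d^2}-y-1$ has distinct roots. The curves $x^d=y+1$ and $y^d=x$ are irreducible. The other curves in {\bf (H2)} are
\begin{equation*}
\alpha x^d-\beta x=\alpha-(\beta y^d-\alpha y),\qquad\alpha\beta\neq0,
\end{equation*}
and they are smooth at infinity. Each side has $d-1$ simple critical points. The two sets of critical values are regular $(d-1)$-gons with different centers, so they share at most $\min(2,d-2)$ points. The singularities of the curve are therefore nodes, and there are fewer than $d-1$ of them. By B\'ezout's theorem the curve is irreducible.

\section{The Local Inequality}\label{LocalSect}

\subsection{Overview}

Throughout this section $v$ is a horseshoe place for $\varphi$. Given a subvariety $Z$, put
\begin{equation*}
u_n(Z)=\mu_{Z,v}(U_n).
\end{equation*}
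Then $1\geq u_0(Z)\geq u_1(Z)\geq\cdots$, and $u_n(Z)=u_0(\varphi^n(Z))$ by Proposition~\ref{HeightProp}~{\bf (b)}. Our goal is the following inequality.

\begin{thm}\label{LocalTheorem}
There is a constant $C_0=C_0(N,d)$ such that, for every subvariety $Z$ with $0<\dim Z<N$ and every $n\geq0$,
\begin{equation*}
u_n(Z)\leq\frac{\omega(Z)}{d^n}+C_0\sum_{j=0}^{n-1}\sqrt{u_j(Z)-u_{j+1}(Z)}.
\end{equation*}
\end{thm}

Since the square root is concave, it suffices to prove this at each place over $v$ of a field of definition of $Z$. After extending scalars, we may therefore assume that $Z$ is defined over a complete discretely valued field $\KK$, with valuation ring $\KK^\circ$ and algebraically closed residue field $\kappa$. All constants in this section depend only on $N$ and $d$.

\subsection{Multiplicities over the residue field}

The next proposition is the only place where {\bf (H2)} is used. It is a form of N\'eron's estimate for heights attached to divisors of degree zero on a curve, made uniform over a family of curves.

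\begin{prop}\label{MultProp}
Let $W$ be an effective cycle of dimension $r\geq1$ and degree $\delta$ on $\PP^N_\kappa$, and put
\begin{equation*}
\ell=d^r\delta-\sum_{a\in\Sigma}\mult_aW.
\end{equation*}
Then $\ell\geq0$, and for each $a\in\Sigma$ we have
\begin{equation*}
\mult_aW\leq d^{r-N}\delta+C_1\sqrt{\delta\ell}.
\end{equation*}
\end{prop}

Let $Y$ be the blow-up of $\PP^N_\kappa$ along $\Sigma$, with exceptional divisors $E_a$, and let $H$ be the pullback of a hyperplane. By {\bf (H1)} and B\'ezout's theorem, the forms $\tilde F_1,\dots,\tilde F_N$ generate the ideal sheaf of $\Sigma$. So $M=dH-\sum_aE_a$ is base-point-free, and these forms define a morphism
\begin{equation*}
f:Y\to\PP^{N-1}_\kappa,\qquad f^*\Ocal(1)=\Ocal(M).
\end{equation*}
Its fibers are the complete intersection curves in {\bf (H2)}. They are irreducible, and they are smooth at the points of $\Sigma$, so they are integral. The morphism $f$ is flat, because $Y$ is smooth and all fibers have dimension one. Each $E_a$ is a section of $f$. A fiber has degree $d^{N-1}$, and its arithmetic genus $\gamma$ satisfies $2\gamma-2=((N-1)d-N-1)d^{N-1}$.

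\begin{lem}\label{NefLemma}
There is a constant $C_2$ such that, for all distinct $a,b\in\Sigma$ and all integers $m\geq1$, the divisor $NdH+m(E_b-E_a)+C_2m^2M$ is nef on $Y$.
\end{lem}

\begin{proof}
Put $\Lcal=\Ocal(NdH+m(E_b-E_a))$. Its degree on a fiber is $e=Nd^N\geq2\gamma$. On an integral curve of arithmetic genus $\gamma$, a line bundle of such a degree is globally generated and has no $H^1$. Hence $f_*\Lcal$ is locally free of rank $\rho=e+1-\gamma$, its formation commutes with base change, and $f^*f_*\Lcal\to\Lcal$ is surjective.

The degree of $f_*\Lcal$ on a line $D\subset\PP^{N-1}_\kappa$ is $\chi(f^{-1}(D),\Lcal)-\rho$. As $f^{-1}(D)$ is a surface, this is a polynomial in $m$ of degree at most two. By the Riemann--Roch theorem on $Y$, its coefficients depend only on $N$ and $d$. So it is at least $-C_3m^2$.

Let $\Gamma\subset Y$ be an integral curve, let $B$ be its normalization, and put $t=M\cdot\Gamma\geq0$. Pull back $f$ along $B\to\PP^{N-1}_\kappa$ to obtain $f_B:S\to B$, and let $\Vcal=f_{B*}\Lcal$. Then $\deg\Vcal\geq-C_3m^2t$.

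We filter $\Vcal$ by the subsheaves $\Vcal_j=f_{B*}\Lcal(-jE_b)$. Since the fibers are integral, $\Vcal_{e+1}=0$. For $0\leq j\leq e$, the quotient $\Vcal_j/\Vcal_{j+1}$ embeds in the restriction of $\Lcal(-jE_b)$ to the section $E_b$ of $S$. Both $H$ and $E_a$ are trivial on $E_b$, and $E_b|_{E_b}=-M|_{E_b}$. So this restriction is a line bundle of degree $(j-m)t\leq et$. It follows that every subsheaf of $\Vcal$ has degree at most $\rho et$.

The map $B\to Y$ gives a section $\iota$ of $f_B$, and hence a surjection $\Vcal\to\iota^*\Lcal$. Applying the last bound to its kernel, we find
\begin{equation*}
\Lcal\cdot\Gamma=\deg\iota^*\Lcal\geq-C_3m^2t-\rho et.
\end{equation*}
We may take $C_2=C_3+\rho e$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{MultProp}]
Let $W'$ be the strict transform of $W$ on $Y$. Since $M$ is base-point-free, $M^{r-1}\cdot W'$ is represented by an effective one-cycle $\Gamma$. We have $H\cdot E_a=0$, and $M$ restricts to the hyperplane class on $E_a$. Therefore
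\begin{equation*}
H\cdot\Gamma=d^{r-1}\delta,\qquad E_a\cdot\Gamma=\mult_aW,\qquad M\cdot\Gamma=\ell.
\end{equation*}
In particular $0\leq\ell\leq d^r\delta$. Lemma~\ref{NefLemma} gives
\begin{equation*}
\mult_aW-\mult_bW\leq\frac{Nd^r\delta}{m}+C_2m\ell
\end{equation*}
for all $m\geq1$. If $\ell=0$, let $m\to\infty$. Otherwise take $m=\lceil\sqrt{d^r\delta/\ell}\,\rceil\leq2\sqrt{d^r\delta/\ell}$. In both cases $\mult_aW-\mult_bW\leq C_1\sqrt{\delta\ell}$. Now average over the $d^N$ points $b\in\Sigma$.
\end{proof}

\subsection{The cycles attached to a subvariety}

Let $Z$ be a subvariety of dimension $r\geq1$ defined over $\KK$. Let $\Zcal_n$ be the closure in $(\PP^N_{\KK^\circ})^{n+1}$ of the image of $Z$ under $(\mathrm{id},\varphi,\dots,\varphi^n)$. This is an integral flat model of $Z$. Its special fiber $\tilde\Zcal_n$ has pure dimension $r$.

Write a point of $\Zcal_n$ as $(\y^{(0)},\dots,\y^{(n)})$. The vectors $\y^{(j+1)}$ and $\Phi(\y^{(j)})$ are linearly dependent. So on the special fiber
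\begin{equation*}
y_0^{(j+1)}\,\tilde F_i(\y^{(j)})=0\qquad(1\leq i\leq N).
\end{equation*}
Thus $\y^{(j+1)}\in\AA^N$ implies $\y^{(j)}\in\Sigma\subset\AA^N$. By descending induction, the open subset of $\tilde\Zcal_n$ on which $\y^{(n)}\in\AA^N$ is contained in $\Sigma^n\times\AA^N$.

Given a word $w\in\Sigma^n$, take the part of the cycle $[\tilde\Zcal_n]$ which lies in $\{w\}\times\AA^N$, and let $Z_w$ be its closure in $\PP^N_\kappa$. Put $\delta_Z(w)=\deg Z_w$. This is a nonnegative integer, and it is positive exactly when $\tilde\Zcal_n$ meets $\{w\}\times\AA^N$.

\begin{lem}\label{MassLemma}
We have $\displaystyle u_n(Z)=\frac1{d^{rn}\deg Z}\sum_{w\in\Sigma^n}\delta_Z(w)$.
\end{lem}

\begin{proof}
Consider the metric on $\Ocal(1)$ defined by $G_n=d^{-n}\log\|\Phi^n\|$ in place of $G$, and let $\mu_n$ be its probability measure on $Z$. This metric comes from the pullback to $\Zcal_n$ of $\Ocal(1)$ on the last factor, which extends $\Ocal(d^n)$. A point of $Z$ lies in $U_n$ if and only if its reduction has $\y^{(n)}\in\AA^N$. By {\bf (M1)}, the right-hand side in the lemma equals $\mu_n(U_n)$.

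Since $G=d^{-n}G\circ\Phi^n$, Lemma~\ref{GreenLemma}~{\bf (b)} shows that $G=G_n$ on the complement of $U_n$, which is open. By {\bf (M2)}, the probability measures $\mu_{Z,v}$ and $\mu_n$ agree on that complement. So they give the same mass to $U_n$.
\end{proof}

\begin{lem}\label{ZoomLemma}
For $w\in\Sigma^n$ and $a\in\Sigma$ we have $\delta_Z(wa)\leq\mult_aZ_w$.
\end{lem}

\begin{proof}
Let $P=(w,a)$. If $P\notin\tilde\Zcal_n$ then $\delta_Z(wa)=0$, so assume that $P\in\tilde\Zcal_n$. Choose an open neighborhood $\Omega$ of $P$ in $\Zcal_n$ on which $y_0^{(n)}$ and $F_0(\y^{(n)})$ do not vanish. Shrink it so that its special fiber lies in $\{w\}\times\AA^N$ and meets $\{w\}\times\Sigma$ only at $P$. On $\Omega$ we normalize $y_0^{(n)}=1$.

The part $\Omega'$ of $\Zcal_{n+1}$ above $\Omega$ is the closure of the graph of $\Phi(\y^{(n)})$. It is therefore the blow-up of the ideal
\begin{equation*}
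I=\bigl(\pi,F_1(\y^{(n)}),\dots,F_N(\y^{(n)})\bigr),
\end{equation*}
which vanishes only at $P$. Let $E$ be the exceptional Cartier divisor. Its support lies in $\{P\}\times\PP^N_\kappa$, and $\Ocal(-E)$ is the pullback of $\Ocal(1)$ from the last factor.

Write the cycle of the special fiber of $\Omega'$ as $W'+T$, where $T$ is supported on $E$ and $W'$ is the strict transform of $Z_w$. The cycle $Z_{wa}$ consists of the components of $T$ which are not at infinity, so $\delta_Z(wa)\leq\deg T$.

The cycle $W'+T$ is the divisor of a uniformizer of $\KK^\circ$. Intersection of Cartier divisors is commutative (\cite{Fulton}, Thm.~2.4 and \S\,20.1), so $E\cdot(W'+T)=0$ in the Chow group of the support of $E$. Intersecting with $(-E)^{r-1}$ and taking degrees, we get
\begin{equation*}
\deg T=(-E)^r\cdot T=(-E)^{r-1}\cdot E\cdot W'.
\end{equation*}
On each component of $Z_w$ through $a$, the ideal $I$ restricts to the maximal ideal of $a$. Hence the last number is $\mult_aZ_w$ (\cite{Fulton}, \S\,4.3).
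\end{proof}

\subsection{The proof of Theorem~\ref{LocalTheorem}}

Let $r=\dim Z$, and write $u_j=u_j(Z)$. For $w\in\Sigma^j$, let $\ell(w)$ be the number attached to the cycle $Z_w$ in Proposition~\ref{MultProp}. Put
\begin{equation*}
p(w)=\frac{\delta_Z(w)}{d^{rj}\deg Z},\qquad\epsilon(w)=\frac{\ell(w)}{d^{r(j+1)}\deg Z}.
\end{equation*}
By Lemma~\ref{MassLemma}, $\sum_{w\in\Sigma^j}p(w)=u_j\leq1$. Lemma~\ref{ZoomLemma} gives $\sum_ap(wa)\leq p(w)-\epsilon(w)$, and so
\begin{equation}\label{LossIneq}
\sum_{w\in\Sigma^j}\epsilon(w)\leq u_j-u_{j+1}.
\end{equation}
Lemma~\ref{ZoomLemma} and Proposition~\ref{MultProp} together give
\begin{equation}\label{SplitIneq}
p(wa)\leq d^{-N}p(w)+C_1\sqrt{p(w)\epsilon(w)}.
\end{equation}

We measure the excess of $p$ over the uniform distribution by
\begin{equation*}
D_j=\sum_{w\in\Sigma^j}\max\bigl(p(w)-d^{-Nj},\,0\bigr).
\end{equation*}
Then $D_0=0$. By (\ref{SplitIneq}), the Cauchy--Schwarz inequality and (\ref{LossIneq}),
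\begin{equation*}
D_{j+1}\leq D_j+d^NC_1\sum_{w\in\Sigma^j}\sqrt{p(w)\epsilon(w)}\leq D_j+d^NC_1\sqrt{u_j-u_{j+1}}.
\end{equation*}
With $C_0=d^NC_1$ it follows that
\begin{equation}\label{CountIneq}
u_n\leq d^{-Nn}\,\#\{w\in\Sigma^n:\delta_Z(w)>0\}+C_0\sum_{j=0}^{n-1}\sqrt{u_j-u_{j+1}}.
\end{equation}

Let $V$ be a hypersurface of degree $\omega(Z)$ containing $Z$. By linear algebra it can be chosen over $\KK$, and by minimality it is geometrically integral. The $n$-th model of $V$ contains $\Zcal_n$. So $\delta_Z(w)>0$ implies $\delta_V(w)\geq1$. Applying Lemma~\ref{MassLemma} to $V$, we see that the number of words counted in (\ref{CountIneq}) is at most
\begin{equation*}
\sum_{w\in\Sigma^n}\delta_V(w)\leq d^{(N-1)n}\,\omega(Z).
\end{equation*}
This proves the theorem. \qed

\section{The Proofs of Theorems~\ref{MainTheorem} and~\ref{PolyTheorem}}

\subsection{The proof of Theorem~\ref{PolyTheorem}}\label{PolySect}

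Use the model of $\varphi$ whose zeroth coordinate is $x_0^d$. At every place $v$, the function $g_v=-\log\|x_0\|_v$ is then the escape rate
\begin{equation*}
g_v(z)=\lim_{n\to\infty}d^{-n}\log\max(1,\|\varphi^n(z)\|_v)
\end{equation*}
on $\AA^N$, and it is $+\infty$ at infinity. Thus $g_v\geq0$ and $g_v\circ\varphi=dg_v$. Put $I_v=\int g_v\,d\mu_{Z,v}\geq0$. By (\ref{HeightIneq}) with $s=x_0$,
\begin{equation}\label{PolyIneq}
N\,\hhat_\varphi(Z)\geq\sum_vn_vI_v.
\end{equation}

Let $v$ be a horseshoe place. Our model is $\pi^{-1}$ times the model of \S\,\ref{DynSect}, with $F_0=x_0^d$. By Lemma~\ref{GreenLemma}~{\bf (b)}, $g_v\geq\lambda_v/(d-1)$ outside $U$. Hence $g_v\geq d^{-n}\lambda_v/(d-1)$ outside $U_n$. With $\tau=(d-1)I_v/\lambda_v$, this gives
\begin{equation*}
1-u_n(Z)\leq\tau d^n\qquad(n\geq0).
\end{equation*}
In particular $u_j(Z)-u_{j+1}(Z)\leq\tau d^{j+1}$. Summing a geometric series in Theorem~\ref{LocalTheorem}, we obtain
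\begin{equation*}
1-\tau d^n\leq\frac{\omega(Z)}{d^n}+4C_0\sqrt{\tau d^n}.
\end{equation*}
Choose $n$ with $2\omega(Z)\leq d^n<2d\,\omega(Z)$. Then $\tau d^n+4C_0\sqrt{\tau d^n}\geq\frac12$. So $\tau d^n\geq c_1$ for some $c_1=c_1(N,d)>0$, and
\begin{equation*}
I_v\geq\frac{c_1}{2d(d-1)}\cdot\frac{\lambda_v}{\omega(Z)}.
\end{equation*}
Insert this in (\ref{PolyIneq}) at every horseshoe place, and apply Proposition~\ref{HeightProp}~{\bf (a)}. \qed

\subsection{Auxiliary forms}\label{AuxSect}

Now let $\varphi$ be any morphism with a horseshoe place $v_0$, and use the model $\Phi=(\pi F_0,F_1,\dots,F_N)$. The symbols $\lambda$, $U_n$ and $u_n$ refer to $v_0$. Implied constants may depend on $K$, $\Phi$ and $v_0$, but on nothing else. The form $x_0$ need no longer be small at the other places, and we construct substitutes for it. We begin with a maximum principle.

\begin{lem}\label{MaxLemma}
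For every form $s$ over $K_{v_0}$, the supremum of $\|s\|_{v_0}$ on $\PP^N$ equals its supremum on $U_1$.
\end{lem}

\begin{proof}
We drop the subscript $v_0$. Let $e=\deg s$, and let $R$ be the supremum on $U_1$. Fix $n\geq1$. The form $s^{d^n}$ is a section of $(\varphi^n)^*\Ocal(e)$, and $\varphi^n$ is finite and flat. So $s^{d^n}$ has a characteristic polynomial, whose $j$-th coefficient $a_j$ is a form of degree $je$. Its roots at $\y$ are the values $s(\x)^{d^n}$ with $\Phi^n(\x)=\y$. As the absolute value is non-archimedean,
\begin{equation*}
\max_{\varphi^n(x)=y}\|s\|(x)^{d^n}=\max_j\|a_j\|(y)^{1/j}.
\end{equation*}
Since $U_n\subset U_1$, we get $\|a_j\|\leq R^{jd^n}$ on $U$. By the upper bound in Lemma~\ref{GreenLemma}~{\bf (a)}, $|a_j(1,z)|\leq R^{jd^n}$ on the unit polydisc. So the coefficients of $a_j$ satisfy the same bound. By the lower bound in Lemma~\ref{GreenLemma}~{\bf (a)}, $\|a_j\|\leq R^{jd^n}\exp(je\lambda)$ everywhere. Hence $\|s\|\leq R\exp(e\lambda d^{-n})$ everywhere. Now let $n\to\infty$.
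\end{proof}

\begin{prop}\label{AuxProp}
There is a constant $C_4$ with the following property. For every $m\geq1$ there is a hypersurface $\Bcal_m$ of degree $d^{4m}$ such that every positive-dimensional subvariety $Z\not\subset\Bcal_m$ satisfies
\begin{equation*}
1-u_0(Z)\leq C_4\bigl(d^m\,\hhat_\varphi(Z)+d^{-m}\bigr).
\end{equation*}
\end{prop}

\begin{proof}
Put $T=d^{2m}$, $q=d^{3m}$ and $e=d^{4m}$, so that $e=T^2$ and $q^2/e=T$.

We first choose a basis of the forms of degree $e$ with small norms. Bases built from iterates in this way go back to Baker \cite{BakerGreen}. The coordinates $\Psi_0,\dots,\Psi_N$ of $\Phi^{2m}$ have degree $T$ and no common zero. So $K[\x]$ is generated as a $K[\Psi]$-module by the monomials of degree at most $(N+1)T$. There is therefore a basis $b_1,\dots,b_\rho$, where $\rho=\binom{e+N}{N}$, consisting of products $\x^\alpha\Psi^\beta$ with $|\alpha|\leq(N+1)T$ and $|\beta|\leq T$. We have $\log\|x_i\|_v\leq c_v$ and $\|\Psi_i\|_v=\|x_i\|_v\circ\varphi^{2m}$. Hence
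\begin{equation}\label{BasisIneq}
\log\|b_i\|_v\leq(N+2)Tc_v\qquad(v\in M_K).
\end{equation}

Let $\Ocal$ be the valuation ring of $K_{v_0}$, and let $\Mcal$ be the $\Ocal$-span of the $b_i$. Let $\Mcal'$ be the image of $\Mcal$ in the space of forms of degree $e$ modulo multiples of $x_0^q$. It is a free $\Ocal$-module of rank
\begin{equation*}
\rho'=\rho-\binom{e-q+N}{N}\leq\rho\,\frac{Nq}{e}.
\end{equation*}
Thus $q\rho'/\rho\leq NT$. We look for a nonzero form $s=\sum_ia_ib_i$ whose image in $\Mcal'/\pi^q\Mcal'$ is zero. If $K$ is a number field, the box principle gives a solution with $a_i\in\ZZ$ and $|a_i|\leq\#(\Ocal/\pi\Ocal)^{NT}$. If $K=k(C)$, fix a nonconstant $t\in\Ocal_{v_0}$. Counting dimensions over $k$ gives a solution with $a_i\in k[t]$ of degree at most $NT\ord_{v_0}(\pi)$.

In both cases $s\in\Mcal$. By (\ref{BasisIneq}), and since $\log\rho\ll T$, there are numbers $A_v\geq0$, almost all zero, with
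\begin{equation*}
\log\|s\|_v\leq A_v\quad(v\in M_K),\qquad\sum_vn_vA_v\ll T.
\end{equation*}
We take $A=A_{v_0}=(N+2)Tc_{v_0}$, so that this bound holds at $v_0$ for every element of $\Mcal$.

We claim that at $v_0$
\begin{equation}\label{GainIneq}
\log\|s\|\leq A-q\lambda/d\qquad\text{outside }U.
\end{equation}
Write $s=x_0^qs_1+s_2$ with $s_2\in\pi^q\Mcal$. Then $\log\|s_2\|\leq A-q\lambda$ and $\log\|x_0^qs_1\|\leq A$ everywhere. On $U_1$ we have $\log\|x_0\|\geq\lambda/d$, by Lemma~\ref{GreenLemma}~{\bf (c)}. So $\log\|s_1\|\leq A-q\lambda/d$ on $U_1$, and therefore everywhere, by Lemma~\ref{MaxLemma}. Outside $U$ we have $\|x_0\|\leq1$, by Lemma~\ref{GreenLemma}~{\bf (b)}. This proves (\ref{GainIneq}).

Let $\Bcal_m=\Div(s)$. If $Z\not\subset\Bcal_m$, then (\ref{HeightIneq}) and (\ref{GainIneq}) give
\begin{equation*}
(N+1)e\,\hhat_\varphi(Z)\geq n_{v_0}\frac{q\lambda}{d}\bigl(1-u_0(Z)\bigr)-\sum_vn_vA_v.
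\end{equation*}
Dividing by $q$ finishes the proof.
\end{proof}

\subsection{The proof of Theorem~\ref{MainTheorem}}

Let $Z$ be a subvariety with $0<\dim Z<N$. Put $Z_j=\varphi^j(Z)$ and
\begin{equation*}
\eta_j=1-u_0(Z_j)=1-u_j(Z),
\end{equation*}
so that $\eta_0\leq\eta_1\leq\cdots$. Proposition~\ref{AuxProp} bounds $\eta_j$ when $\omega(Z_j)$ is large. Theorem~\ref{LocalTheorem} shows that $\omega(Z_j)$ is large when the later $\eta_i$ are small. We combine the two by descending induction.

\begin{lem}\label{InductionLemma}
There is a number $\eta>0$, independent of $Z$, such that the following holds for every $l\geq0$. If $\hhat_\varphi(Z_l)\leq1$ and $\eta_l\leq\eta$, then $\omega(Z)\geq\frac12d^l$.
\end{lem}

\begin{proof}
Put $C_5=d^2\max(1,2C_4)$. Choose $\eta\in(0,\frac14]$ so small that
\begin{equation}\label{EtaChoice}
C_0\sum_{n\geq0}\sqrt{\min\bigl(\eta,\,C_5d^{-n/4}\bigr)}\leq\frac14.
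\end{equation}
We show that $\omega(Z_j)\geq\frac12d^{l-j}$ for $j=l,l-1,\dots,0$. This is clear for $j=l$. Suppose that it holds for all indices $i$ with $j<i\leq l$. We claim that for these indices
\begin{equation}\label{EtaDecay}
\eta_i\leq\min\bigl(\eta,\,C_5d^{-(l-i)/4}\bigr).
\end{equation}
We have $\eta_i\leq\eta_l\leq\eta$. Put $n=l-i$. If $n<6$, the second bound exceeds $1$. If $n\geq6$, take $m=\lfloor(n-2)/4\rfloor\geq1$. Then $d^{4m}\leq d^{n-2}<\frac12d^n\leq\omega(Z_i)$, so $Z_i\not\subset\Bcal_m$. Also $\hhat_\varphi(Z_i)\leq d^{-n}$. Proposition~\ref{AuxProp} now gives
\begin{equation*}
\eta_i\leq C_4(d^{m-n}+d^{-m})\leq2C_4d^{-m}\leq C_5d^{-n/4},
\end{equation*}
which proves (\ref{EtaDecay}).

Apply Theorem~\ref{LocalTheorem} to $Z_j$ at level $l-j$. Using (\ref{EtaChoice}) and (\ref{EtaDecay}), we get
\begin{equation*}
\frac34\leq1-\eta_l\leq\frac{\omega(Z_j)}{d^{l-j}}+C_0\sum_{i=j+1}^{l}\sqrt{\eta_i}\leq\frac{\omega(Z_j)}{d^{l-j}}+\frac14.
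\end{equation*}
This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainTheorem}]
Fix $m\geq1$ with $C_4d^{-m}\leq\eta/2$, and then $\epsilon\in(0,1]$ with $C_4d^m\epsilon\leq\eta/2$. Write $\Bcal=\Bcal_m$. By Proposition~\ref{AuxProp} and Lemma~\ref{InductionLemma},
\begin{equation}\label{Implication}
Z_l\not\subset\Bcal\ \text{ and }\ \hhat_\varphi(Z_l)\leq\epsilon\quad\Longrightarrow\quad\omega(Z)\geq\tfrac12d^l.
\end{equation}

Let $\Ecal=\bigcap_{i\geq0}\varphi^{-i}(\Bcal)$. This is a proper closed set with $\varphi(\Ecal)\subset\Ecal$. By noetherianity, $\Ecal=\bigcap_{i=0}^{i_0}\varphi^{-i}(\Bcal)$ for some $i_0$. For the same reason, the decreasing sequence of closed sets $\varphi^n(\Ecal)$ stabilizes. The map $\varphi$ permutes the irreducible components of the stable set. These components are the periodic subvarieties $Y_i$ of the theorem.

Suppose that no iterate of $Z$ lies in any $Y_i$. Then no iterate of $Z$ lies in $\Ecal$. Choose $l_0$ with $2\omega(Z)<d^{l_0}\leq2d\,\omega(Z)$. Since $Z_{l_0}\not\subset\Ecal$, there is an index $l$ with $l_0\leq l\leq l_0+i_0$ and $Z_l\not\subset\Bcal$. The conclusion of (\ref{Implication}) fails for this $l$, so $\hhat_\varphi(Z_l)>\epsilon$. Therefore
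\begin{equation*}
\ess_\varphi(Z)\geq\hhat_\varphi(Z)>\epsilon d^{-l}\geq\frac{\epsilon}{2d^{i_0+1}}\cdot\frac1{\omega(Z)}.\qedhere
\end{equation*}
\end{proof}

\section{Two Applications}\label{ApplicationsSect}

In this section $\varphi$ is a polynomial endomorphism with $\Lambda=\Lambda(\varphi)>0$, and $c=c(N,d)$ is the constant of Theorem~\ref{PolyTheorem}.

\subsection{Lehmer's problem for dynamical Mahler measures}

Let $\mu_v=\mu_{\PP^N,v}$ be the equilibrium measure of $\varphi$ at $v$. The dynamical Mahler measure of a nonzero polynomial $P\in K[z_1,\dots,z_N]$ is
\begin{equation*}
m_\varphi(P)=\sum_{v\in M_K}n_v\int\log|P|_v\,d\mu_v.
\end{equation*}
For the power map and a primitive integer polynomial, this is the classical logarithmic Mahler measure. Lehmer's problem asks whether its positive values are bounded away from zero. For split maps these measures were studied by Carter--Lal\'in--Manes--Miller--Mocz \cite{CLMMM}. For our maps the answer is yes, and there are no analogues of the cyclotomic polynomials.

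\begin{cor}
Every nonconstant $P\in K[z_1,\dots,z_N]$ satisfies $m_\varphi(P)\geq Nc\,\Lambda$. In particular, if $d>N$, then for almost all polynomial endomorphisms $\varphi$ over $\QQ$ we have $m_\varphi(P)\geq c\,h(\varphi)$ for all nonconstant $P$.
\end{cor}

\begin{proof}
Use the model of \S\,\ref{PolySect}. By Proposition~\ref{HeightProp}~{\bf (b)}, $\hhat_\varphi(\PP^N)=0$. So (\ref{HeightIneq}), with $s=x_0$, shows that each $g_v$ vanishes $\mu_v$-almost everywhere. If $s$ is the homogenization of $P$, it follows that $\|s\|_v=|P|_v$ almost everywhere. Write $\Div(s)=\sum_im_iZ_i$. Proposition~\ref{HeightProp}~{\bf (c)} gives
\begin{equation*}
m_\varphi(P)=N\sum_im_i\deg(Z_i)\,\hhat_\varphi(Z_i).
\end{equation*}
Each $Z_i$ meets $\AA^N$ and has $\omega(Z_i)=\deg Z_i$. Now apply Theorem~\ref{PolyTheorem} and Proposition~\ref{ExistenceProp}~{\bf (b)}.
\end{proof}

\subsection{Small points on hypersurfaces and iterated preimages}

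Since Theorem~\ref{PolyTheorem} has no exceptions in $\AA^N$, it gives finiteness of small points, and not only non-density. Since it has no logarithmic loss, it also bounds the number of components of iterated preimages.

\begin{cor}
Let $V$ be a subvariety which meets $\AA^N$ and has dimension $r$, where $0<r<N$.
\begin{quote}
{\bf (a)} Only finitely many points $x\in(V\cap\AA^N)(\Kbar)$ satisfy $\hhat_\varphi(x)\leq c\Lambda/(2\omega(V))$. In particular, $V\cap\AA^N$ contains only finitely many preperiodic points. \\
{\bf (b)} For every $n\geq0$, the number of irreducible components of $\varphi^{-n}(V)$ over $\Kbar$ is at most
\begin{equation*}
\deg V\cdot\Bigl(\frac{N\,\hhat_\varphi(V)}{c\Lambda}\Bigr)^{N-r}.
\end{equation*}
\end{quote}
\end{cor}

\begin{proof}
{\bf (a)} Otherwise the Zariski closure of these points has a component $Z$ of positive dimension. It meets $\AA^N$, and it satisfies $\omega(Z)\leq\omega(V)$ and $\ess_\varphi(Z)\leq c\Lambda/(2\omega(V))$. This contradicts Theorem~\ref{PolyTheorem}.

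{\bf (b)} Since $\varphi^n$ is finite and flat, each component $Z$ of $\varphi^{-n}(V)$ has dimension $r$ and maps onto $V$. So $Z$ meets $\AA^N$ and $\hhat_\varphi(Z)=d^{-n}\hhat_\varphi(V)$. Theorem~\ref{PolyTheorem} and (\ref{ChardinIneq}) give
\begin{equation*}
\deg Z\geq\Bigl(\frac{c\Lambda\,d^n}{N\,\hhat_\varphi(V)}\Bigr)^{N-r}.
\end{equation*}
The degrees of the components add up to at most $d^{n(N-r)}\deg V$, and the bound follows.
\end{proof}

\end{document}
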